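\documentclass[a4paper, 12pt]{article}
\usepackage{enumerate, theorem}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage[height=22.5cm, width=15cm]{geometry}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\parag}[1]{\paragraph{\sc{#1.}}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title{Direct images and quotients without properness.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parag{Abstract}
We prove that the image of an irreducible complex space by a holomorphic map is analytic as soon as it is closed. More generally, for a map of rank $r$, the closure of the image is analytic when it exceeds the image by a set of zero $(2r-1)$-dimensional Hausdorff measure. The proof also applies to locally compact subsets of a Hilbert space. This gives necessary and sufficient conditions, free of any properness assumption, in Cartan's quotient theorem and in the universal reparametrization theorem for families of cycles. As an application we characterize the singular foliations of a compact complex manifold which have a meromorphic quotient.

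\parag{AMS Classification} 32 C 25, 32 C 15, 32 D 20, 32 H 02, 32 H 04.

\parag{Key words} Direct image theorem, analytic quotients, meromorphic quotients, finite type cycles, removable singularities.

\tableofcontents

\section{Introduction.}

A quotient of a complex space is usually obtained as an image. Each point is sent to the values of some invariant functions, or to its class seen as a cycle, and a direct image theorem says that the result is a complex space.

The known direct image theorems all carry a finiteness assumption. R. Remmert [R.57] requires the map to be proper. N. Kuhlmann [K.64] requires it to be semi-proper: locally on the target, the whole image is covered by the image of one compact set. D. Mathieu [M.00] extends this to Banach targets, and D. Barlet [B.13] deduces the version with values in the space $\mathcal{C}_n^f(M)$ of finite type cycles on which his theorem on meromorphic quotients rests. The present state of this theory is described in [BM.23]. In another direction, Y. Peterzil and S. Starchenko [PS.04] show that an image which is closed and subanalytic is analytic. For quotients the situation is the same: H. Cartan [C.60] treats proper equivalence relations and H. Grauert [G.83] semi-proper ones.

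These assumptions serve to prevent infinitely many pieces of the image from accumulating at a point. The purpose of this article is to show that the irreducibility of the source already prevents this, once the obvious necessary condition is satisfied.
\begin{itemize}
\item {\it The image of an irreducible complex space by a holomorphic map is analytic if and only if it is closed.}
\end{itemize}
In fact the image need not be quite closed. Denote by $\Ha^s$ the $s$-dimensional Hausdorff measure.
\begin{itemize}
\item {\it If $X$ is irreducible, if $f : X \to Y$ is holomorphic of rank $r \geq 1$ and if $\Ha^{2r-1}\big(\overline{f(X)} \setminus f(X)\big) = 0$, then $\overline{f(X)}$ is analytic} (theorem \ref{direct}).
\end{itemize}
The exponent is optimal. The exceptional set is not assumed to be closed, and $f(X)$ is not assumed to be locally closed at any point. The local result behind this statement, theorem \ref{main}, also contains the extension theorems of Thullen and Remmert--Stein [RS.53] and of B. Shiffman [Sh.68]. For other criteria with a closed exceptional set see [Ch.17].

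The local result holds in a Hilbert space. It can therefore be applied when the complex structure of the target is what has to be constructed.
\begin{itemize}
\item {\it A Hausdorff continuous image of an irreducible weakly normal complex space is a complex space if and only if it is locally compact and its points are locally separated by invariant holomorphic functions} (theorem \ref{cartan}).
\item {\it The image in $\mathcal{C}_n^f(M)$ of an irreducible f-analytic family of cycles is a complex space if and only if it is locally compact} (theorem \ref{cycles}).
\end{itemize}
So, for irreducible families, local compactness is the exact topological condition in the direct image theorem of [M.00], [B.13] and [BM.23]. We also obtain the analyticity criterion of Cartan [C.58] and Baily--Borel [BB.66] with no condition on the incidence of the strata (corollary \ref{strata}), and a necessary and sufficient condition for a foliation of a compact manifold, K\"ahler or not, to have a meromorphic quotient (theorem \ref{foliation}). We do not decide whether strong quasi-properness can be removed from the main theorem of [B.13].

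The usual proofs proceed by induction on the dimension of the fibers, and they need the locus of big fibers to be under control. We argue differently. We show that the closure of the image satisfies a maximum principle, and that the set of its non analytic points satisfies it again. Iterating transfinitely, we find that a connected manifold which maps an open set into the non analytic locus is mapped entirely into it. This is incompatible with the density of the image.

Several of the tools come from the theory of pseudoconcave sets and uniform algebras. The derived set is due to K. Oka and T. Nishino [N.62], for pseudoconcave sets in $\C^2$, and B. Aupetit and J. Zem\'anek used its transfinite iteration to study countable analytic multifunctions (see [A.91], ch. VII). Proposition \ref{bishop} is a form of a theorem of E. Bishop [Bi.63], proved as in [AW.98], ch. 11. Its localization at an isolated point of a fiber is due to R. Basener [Ba.72]. The strictly convex perturbation in lemma \ref{max} is a device familiar from Z. S\l odkowski [Sl.86]. We prove the forms of these results that we need, because the codimension is arbitrary here and no pseudoconcavity is given in advance.

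\section{The local theorem.}

\subsection{Conventions and statement.}

Complex spaces are reduced, Hausdorff and countable at infinity. We use the following classical facts (see [GR.84] and [Ch.89], and [BMi.97] for the last one).
\begin{enumerate}[a)]
\item The image of an analytic set by a proper holomorphic map with finite fibers is analytic, of the same dimension.
\item On a weakly normal space, a continuous function is holomorphic if it is so on the regular part, and a continuous map is holomorphic if its graph is analytic.
\item (Rad\'o) A continuous function on a manifold which is holomorphic outside its zero set is holomorphic.
\item Let $F$ be a closed subset of a domain $W \subset \C^r$ with $\Ha^{2r-1}(F) = 0$. Then $W \setminus F$ is connected, and a continuous function on $W$ which is holomorphic outside $F$ is holomorphic.
\item (Hironaka) An irreducible complex space has a proper modification which is a connected manifold.
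\end{enumerate}

Let $H := \ell^2(\mathbb{N})$, with coordinates $z_j$; we regard each $\C^m$ as a subspace of $H$. A map from a complex space to $H$ is called {\bf holomorphic} if it is continuous and has holomorphic coordinates. On a manifold this is the usual notion, and the map is locally Lipschitz. Polynomials on $H$ are always continuous, hence Lipschitz on bounded sets. The {\bf rank} of a holomorphic map on an irreducible space is the maximal rank of its differential on the regular part.

A {\bf sheet} of dimension $\rho$ is the image of a polydisc of $\C^\rho$ by an injective holomorphic immersion into $H$. It has positive $\Ha^{2\rho}$-measure and zero $\Ha^{2\rho+1}$-measure. A holomorphic map of constant rank $\rho$ on a manifold is locally a submersion followed by the parametrization of a sheet. By induction on the dimension, an analytic set is a countable union of manifolds on which a given holomorphic map has constant rank. So we have:
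\begin{itemize}
\item The image of an analytic set which has dimension $< r$, or along which the differential has rank $< r$, is a countable union of sheets of dimension $< r$. It is therefore $\Ha^{2r-1}$-negligible. $\hfill (*)$
\end{itemize}

Fix an integer $r \geq 1$.

\begin{defn}
A locally compact subset $C$ of $H$ is {\bf analytic at} $p \in C$ if there exist a weakly normal complex space $Z$ of pure dimension $r$ and a holomorphic map $\psi : Z \to H$ which is a homeomorphism onto an open neighbourhood of $p$ in $C$. Such a $\psi$ is a {\bf chart} of $C$. The {\bf derived set} $C'$ is the closed subset of $C$ formed by the points at which $C$ is not analytic.
\end{defn}

For $C \subset \C^m$ this is the usual notion, by a). Note that a chart is an immersion on a dense open subset of $Z$. Two elementary lemmas on charts are proved in the appendix.

\begin{thm}\label{main}
Let $X$ be a complex manifold with connected components $X_i$, and let $f : X \to H$ be a holomorphic map which has rank $r$ on each $X_i$. Let $A$ be a locally compact subset of $H$ containing $f(X)$ as a dense subset, and assume that
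$$ \Ha^{2r-1}\big(A \setminus f(X)\big) = 0. $$
Then the following holds.
\begin{enumerate}[i)]
\item $A'$ is nowhere dense in $A$.
\item If $Y$ is a connected manifold and $h : Y \to A$ is holomorphic, then $h^{-1}(A')$ is either equal to $Y$ or nowhere dense in $Y$.
\item $A'$ is the closure in $A$ of the union of those $f(X_i)$ which are contained in $A'$.
\end{enumerate}
In particular $A$ is analytic at every point if no $f(X_i)$ is nowhere dense in $A$, for instance if $X$ is connected.
\end{thm}

\parag{Remark} Let $N$ be closed in an open set $\Omega \subset \C^m$, and let $B$ be analytic of pure dimension $r$ in $\Omega \setminus N$. If $\Ha^{2r-1}(N) = 0$, the choice $X = B_{reg}$, $A = \bar B \cap \Omega$ gives Shiffman's theorem. If $N$ is an irreducible analytic set of dimension $r$, the choice $X = B_{reg} \sqcup N_{reg}$, $A = B \cup N$ gives the theorem of Thullen and Remmert--Stein: $A'$ is empty or equal to $N$.

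\bigskip

The rest of this section is the proof of the theorem. Let $X^0$ be the dense open set where $df$ has rank $r$. Then $f(X^0)$ is a countable union of $r$-dimensional sheets $D_\nu$, each of which is the image of an open subset of some $X_i$ by a submersion. Put $E := A \setminus f(X^0)$. By $(*)$ we have
$$ A = E \cup \bigcup_\nu D_\nu, \qquad \Ha^{2r-1}(E) = 0, \qquad \Ha^{2r+1}(A) = 0, $$
and the union of the $D_\nu$ is dense in $A$.

\subsection{Proper projections.}

\begin{defn}
A {\bf projection} of a closed subset $C$ of $A$ is a triple $(U, g, W)$, where $U$ is open in $C$, $W$ is a domain in $\C^r$, and $g : H \to \C^r$ is a polynomial map inducing a proper map $U \to W$. We write $U_w := U \cap g^{-1}(w)$.
\end{defn}

\begin{lemma}\label{sard}
For each polynomial map $g : H \to \C^r$ there is a set $F_g \subset \C^r$ with $\Ha^{2r-1}(F_g) = 0$ and the following property. For $w \notin F_g$ the set $A \cap g^{-1}(w)$ is countable, and each of its points lies on a sheet $D_\nu$ on which $g$ is locally biholomorphic at this point.
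\end{lemma}

\parag{Proof} Take the union of $g(E)$ and of the sets of critical values of $g$ on the $D_\nu$. It is negligible by $(*)$. A fiber over any other point avoids $E$ and is discrete in each sheet. $\hfill \blacksquare$

\begin{lemma}\label{local}
Let $C$ be closed in $A$, let $p \in C$ and let $g : H \to \C^r$ be a polynomial map. Assume that the fiber of $g_{\vert C}$ through $p$ is totally disconnected near $p$. Then $C$ has projections $(U, g, W)$ in which $U$ is an arbitrarily small neighbourhood of $p$.
\end{lemma}

\parag{Proof} The fiber $\Phi$ is locally compact, so $p$ has arbitrarily small neighbourhoods $K$ in $\Phi$ which are compact and open. Choose a small relatively compact open subset $O$ of $C$ with $\bar O \cap \Phi = K \subset O$. The compact set $g(\partial O)$ does not contain $g(p)$. Take for $W$ a ball around $g(p)$ which avoids it, and put $U := O \cap g^{-1}(W)$. $\hfill \blacksquare$

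\begin{lemma}\label{generic}
Let $g : H \to \C^r$ be a polynomial map, $p \in A$ and $\varepsilon > 0$. There is a polynomial map $L : H \to \C^r$ with $\vert L(z)\vert \leq \varepsilon \Vert z-p\Vert^2$ such that the fiber of $(g + L)_{\vert A}$ through $p$ is totally disconnected.
\end{lemma}

\parag{Proof} We may assume that $p = 0$ and $g(0) = 0$. Put $L(z) := \sum_j z_j^2\, c_j$, where the $c_j$ are independent random vectors, uniformly distributed in the ball of radius $\varepsilon$ of $\C^r$. The set $A \setminus \{0\}$ is the union of the sets
$$ A_{j,k} := \{ z \in A \ / \ \Vert z\Vert \leq k, \ \vert z_j\vert \geq 1/k \}. $$
Fix $j$ and $k$. On $A_{j,k}$ the maps $g + L$ have a common Lipschitz constant $\Lambda$. Let $S \subset A_{j,k}$ have diameter at most $\rho$, and fix $z \in S$. If $g + L$ vanishes somewhere on $S$, then $\vert g(z) + L(z)\vert \leq \Lambda\rho$. Fixing all the $c_i$ with $i \neq j$, we see that this inequality has probability at most $(\Lambda k^2 \rho/\varepsilon)^{2r}$.

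For each $m$, cover $A_{j,k}$ by sets $S_i$ of diameter at most $\rho_i > 0$, with $\sum \rho_i^{2r+1} \leq 2^{-m}$. Let $N_m$ be the sum of the $\rho_i$ over those $i$ for which the above inequality holds. The expectation of $N_m$ is $O(2^{-m})$, so $N_m \to 0$ almost surely. Hence, almost surely, the zero set of $g + L$ in each $A_{j,k}$, and so in $A$, is $\Ha^1$-negligible. It is then totally disconnected, because the length of a connected set is at least its diameter. $\hfill \blacksquare$

\subsection{Full sets.}

\begin{defn}
A closed subset $C$ of $A$ is {\bf full} if, for every projection $(V, g, W)$ of $A$, the set $g(C \cap V)$ is empty or equal to $W$.
\end{defn}

As the fibers of a projection are compact, the intersection of a decreasing family of full sets is full.

\begin{prop}\label{Afull}
The set $A$ is full.
\end{prop}

\parag{Proof} Let $(V, g, W)$ be a projection of $A$ with $V \neq \emptyset$. The set $g(V)$ is closed in $W$. By lemma \ref{sard} each point of $g(V) \setminus F_g$ is interior to $g(V)$, so the boundary of $g(V)$ in $W$ is $\Ha^{2r-1}$-negligible. By d), we have $g(V) = W$ as soon as $g(V)$ has an interior point.

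We reduce to this case by a perturbation. By density, $V$ contains a point $p$ of some sheet $D_\nu$. Choose a linear map $\ell : H \to \C^r$ whose restriction to $D_\nu$ has rank $r$ at $p$. For small $t \neq 0$ the same is true of $g_t(z) := g(z) + t\,\ell(z-p)$. Let $W_1 \subset\subset W_2 \subset\subset W$ be domains containing $g(p)$, and let $K$ be the compact set $V \cap g^{-1}(\bar W_2)$. For small $t$ the set $V_t := K \cap g_t^{-1}(W_1)$ has no point over $\partial W_2$, so it is open in $A$, and $(V_t, g_t, W_1)$ is a projection of $A$. For $t \neq 0$ its image has an interior point, hence $W_1 \subset g_t(K)$. Letting $t$ tend to $0$ we get $W_1 \subset g(K)$. $\hfill \blacksquare$

\bigskip

In what follows a {\bf disc} is a closed round disc in an affine complex line of $\C^r$.

\begin{lemma}\label{max}
Let $C$ be full, let $(U, g, W)$ be a projection of $C$, and let $\Delta \subset W$ be a disc. Put $\Gamma := U \cap g^{-1}(\partial\Delta)$. For every $a \in U \cap g^{-1}(\Delta)$ and every polynomial $P$ we have
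$$ \re P(a) \leq \sup_\Gamma \re P. $$
In particular $\Gamma$ is not empty if such a point $a$ exists.
\end{lemma}

\parag{Proof} Write $w = (w_1, w'') \in \C \times \C^{r-1}$. We may assume that $\Delta = \{\vert w_1\vert \leq 1, \ w'' = 0\}$ and that $W$ contains $\Pi := \{\vert w_1\vert \leq 1, \ \vert w''\vert \leq \delta\}$, with $\delta > 0$. Let $K$ and $K_b$ be the compact subsets of $U$ lying over $\Pi$ and over its boundary.

Suppose that $\re P < \re P(a)$ on $\Gamma = K_b \cap \{g'' = 0\}$. For $M$ large we have $\re P - M\vert g''\vert^2 < \re P(a)$ on $K_b$. So, for $\varepsilon > 0$ small, the function
$$ \phi(z) := \re P(z) - M\vert g''(z)\vert^2 + \varepsilon \Vert z\Vert^2 $$
is less than $\phi(a)$ on $K_b$. Its maximum on $K$ is attained at a point $p \notin K_b$, which is a local maximum of $\phi$ on $C$. Define a polynomial map $h = (h_1, h'')$, vanishing at $p$, by
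$$ h'' := g'' - g''(p), \qquad h_1(z) := P(z) - P(p) - 2M\langle h''(z), g''(p)\rangle + 2\varepsilon\langle z-p, p\rangle. $$
For $z \in C$ near $p$, the inequality $\phi(z) \leq \phi(p)$ reads
$$ \re h_1(z) \leq -\varepsilon\Vert z-p\Vert^2 + M\vert h''(z)\vert^2. $$
Lemma \ref{generic} gives $\tilde h = h + L$, with $\vert L(z)\vert \leq \frac{\varepsilon}{2}\Vert z-p\Vert^2$, whose fiber in $A$ through $p$ is totally disconnected. If $z \in C$ is close to $p$ and $\tilde h''(z) = 0$, then $\vert h''(z)\vert \leq \frac{\varepsilon}{2}\Vert z-p\Vert^2$, and so
$$ \re \tilde h_1(z) \leq -\frac{\varepsilon}{2}\Vert z-p\Vert^2 + \frac{M\varepsilon^2}{4}\Vert z-p\Vert^4 \leq 0. $$
By lemma \ref{local} there is a projection $(V, \tilde h, W_1)$ of $A$ with $V$ a small neighbourhood of $p$. The set $\tilde h(C \cap V)$ contains $0$ and contains no point $(t, 0)$ with $t > 0$. This contradicts the fullness of $C$. $\hfill \blacksquare$

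\begin{prop}\label{bishop}
Let $C$ be full and let $(U, g, W)$ be a projection of $C$ with $U \neq \emptyset$.
\begin{enumerate}[i)]
\item We have $g(U) = W$.
\item If $U_w$ is finite for all $w$ in a set of positive outer Lebesgue measure, then $C$ is analytic at every point of $U$.
\end{enumerate}
\end{prop}

\parag{Proof} {\it First step: representing measures.} Let $\Delta = \{w_0 + \zeta v \ / \ \vert\zeta\vert \leq 1\}$ be a disc in $W$ and let $a \in U_{w_0}$. On $g^{-1}(\Delta)$ the parameter $\zeta$ is the restriction of a polynomial on $H$. Lemma \ref{max} gives $\vert P(a)\vert \leq \sup_\Gamma \vert P\vert$ for all polynomials $P$. By the Hahn--Banach theorem there is a probability measure $\mu$ on $\Gamma$ with $\int P\, d\mu = P(a)$ for all $P$.

We have $\int \zeta^m P\, d\mu = 0$ for $m \geq 1$. Taking $P = 1$, we see that $\zeta_*\mu$ is the Haar measure of the unit circle. So $\partial\Delta \subset g(U)$. It follows that the closed set $g(U)$ is open in $W$, which proves i).

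Disintegrate $\mu$ into probability measures $\mu_\zeta$ on the fibers $U_{w_0 + \zeta v}$, $\vert\zeta\vert = 1$, and put $P^\mu(\zeta) := \int P\, d\mu_\zeta$. The same identities show that $P^\mu$ is the boundary value of a bounded holomorphic function on the unit disc, whose value at $0$ is $P(a)$.

\medskip

{\it Second step: all fibers are finite.} For an integer $k \geq 1$ and a continuous linear form $\ell$ on $H$, put
$$ u(w) := \max\Big\{ \log \prod_{0 \leq i < j \leq k} \vert \ell(a_i) - \ell(a_j)\vert \ \ / \ \ a_0, \dots, a_k \in U_w \Big\}. $$
This function is upper semi-continuous, by properness. Given $\Delta$ and $a_0, \dots, a_k \in U_{w_0}$, choose measures $\mu^0, \dots, \mu^k$ as above and put
$$ \Theta := \det\big[ (\ell^i)^{\mu^j} \big]_{0 \leq i, j \leq k}. $$
This is a bounded holomorphic function, and $\Theta(0)$ is the Vandermonde determinant of the $\ell(a_j)$. For almost every $\zeta$ on the circle, $\Theta(\zeta)$ is an average of Vandermonde determinants of points of $U_{w_0 + \zeta v}$, so $\log\vert\Theta(\zeta)\vert \leq u(w_0 + \zeta v)$. Jensen's inequality now shows that $u$ is plurisubharmonic or identically $-\infty$.

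Under the assumption of ii) there is a $k$ such that $U_w$ has at most $k$ points for $w$ in a set of positive outer measure. Then $u \equiv -\infty$ for every $\ell$, so every fiber has at most $k$ points. From now on $k$ is the maximal number of points in a fiber.

\medskip

{\it Third step: the branched covering.} Lemma \ref{local} and i) show that $g : U \to W$ is open. So the set $W^*$ of points having $k$ preimages is open. Over a small ball in $W^*$, the set $U$ is the disjoint union of the images of $k$ continuous sections $s_1, \dots, s_k$. Apply the first step to the image of $s_i$. On the boundary of each disc, $P \circ s_i$ agrees with a holomorphic function which has the same value as $P \circ s_i$ at the center. Hence $P \circ s_i$ is harmonic on each line, and then holomorphic on each line. So the $s_i$ are holomorphic.

Choose $\ell$ injective on one fiber over $W^*$. Define $\delta := \prod_{i \neq j} (\ell \circ s_i - \ell \circ s_j)$ on $W^*$, and $\delta := 0$ elsewhere. When $w \in W^*$ tends to a point of $W \setminus W^*$, two points of $U_w$ come together, by properness. So $\delta$ is continuous, and it is holomorphic by c). Its zero set $N$ is a nowhere dense analytic subset of $W$. The coefficients of the polynomial $\prod_i (t - \ell \circ s_i)$ are holomorphic on $W \setminus N$ and locally bounded on $W$, so they extend to $W$. Let $T$ be the normalization of the hypersurface of $W \times \C$ that this polynomial defines.

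Over $W \setminus N$ the map $(g, \ell)$ identifies $U$ with $T$. Its inverse $\psi$ has locally bounded holomorphic coordinates, which extend to the normal space $T$. Over a compact subset of $W$, the map $\psi$ takes its values in a compact subset of $U$, on which the coordinates define the topology. So $\psi$ extends to a holomorphic map $T \to U$ over $W$, which is proper with finite fibers. It is onto, because $U \setminus g^{-1}(N)$ is dense in $U$ by the openness of $g$. We conclude by lemma \ref{finite}. $\hfill \blacksquare$

\subsection{Derived sets.}

\begin{prop}\label{derived}
If $C$ is full, then $C'$ is nowhere dense in $C$ and $C'$ is full.
\end{prop}

\parag{Proof} By lemmas \ref{generic} and \ref{local}, each non empty open subset of $C$ contains the source $U \neq \emptyset$ of a projection $(U, g, W)$ of $C$. Fix a countable basis $(O_m)$ of relatively compact open subsets of $U$, and a countable basis $(W_n)$ of $W$ made of balls. For $w \in W \setminus F_g$ the fiber $U_w$ is non empty, compact and countable, so it has an isolated point. Hence there is an $m$ such that $\bar O_m \cap U_w$ is a single point, lying in $O_m$. There is then an $n$ with $w \in W_n$ and $W_n \cap g(\partial O_m) = \emptyset$. Some pair $(m, n)$ occurs for a set of $w$ of positive outer measure. Proposition \ref{bishop} applies to the projection $(O_m \cap g^{-1}(W_n), g, W_n)$, and gives a point of $U$ outside $C'$. This proves the first assertion.

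Now let $(V, g, W)$ be a projection of $A$ with $g(C' \cap V) \neq W$. This image is closed in $W$, so it avoids a ball $W_0$. For $w \in W_0 \setminus F_g$ the fiber $C \cap V_w$ is compact and countable. Read in the charts of $C$, it is an analytic set, so it is discrete and hence finite. Proposition \ref{bishop}, applied to $(C \cap V, g, W)$, gives $C' \cap V = \emptyset$. $\hfill \blacksquare$

\parag{Proof of theorem \ref{main}} Assertion i) follows from propositions \ref{Afull} and \ref{derived}.

Define $A_0 := A$, $A_{\alpha+1} := A_\alpha'$, and $A_\lambda := \bigcap_{\alpha < \lambda} A_\alpha$ for a limit ordinal $\lambda$. All these sets are full, and they decrease strictly as long as they are not empty. So each point of $A$ belongs to $A_\alpha \setminus A_{\alpha+1}$ for a unique ordinal $\alpha$, which we call its level.

Let us prove ii). Let $O$ be the interior of the closed set $h^{-1}(A_1)$, and suppose that $O$ is neither empty nor equal to $Y$. Its boundary $\partial O$ is not empty, and $h(\partial O) \subset A_1$. As $O$ is the interior of $\bar O$, each neighbourhood of a point of $\partial O$ meets both $O$ and $Y \setminus \bar O$.

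Choose $y \in \partial O$ such that the level $\alpha$ of $h(y)$ is minimal. Then $\alpha \geq 1$, we have $h(\partial O) \subset A_\alpha$, and $A_\alpha$ is analytic at $h(y)$. By lemma \ref{pullback}, $N := Y_0 \cap h^{-1}(A_\alpha)$ is an analytic subset of a small connected open neighbourhood $Y_0$ of $y$. It contains $Y_0 \cap \partial O$. If $N \neq Y_0$, then $Y_0 \setminus N$ is connected and dense in $Y_0$. It therefore meets both $O$ and $Y \setminus \bar O$ without meeting $\partial O$, which is impossible. So $h(Y_0) \subset A_\alpha \subset A_1$. This means that $y \in O$, a contradiction.

To prove iii), let $B \subset A_1$ be the closure described there, and suppose that $B \neq A_1$. By proposition \ref{derived} applied to $A_1$, there is an $r$-dimensional sheet $S$ which is open in $A_1$, disjoint from $B$ and disjoint from $A_2$. As $\Ha^{2r}(S) > 0$ and $\Ha^{2r}(E) = 0$, we have $\Ha^{2r}(S \cap D_\nu) > 0$ for some $\nu$. The preimage of $S$ in the polydisc parametrizing $D_\nu$ has positive measure, and it is locally analytic by lemma \ref{pullback}. So it has an interior point. Hence $f$ maps a non empty open subset of some $X_i$ into $S$. By ii) we get $f(X_i) \subset A_1$, so $f(X_i) \subset B$. This contradicts $S \cap B = \emptyset$.

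The last assertion follows from i) and iii). $\hfill \blacksquare$

\section{Direct images and quotients.}

\subsection{The global criterion.}

Let $X$ be an irreducible weakly normal complex space, and let $q : X \to Q$ be a continuous map to a Hausdorff space. Denote by $\Oc_Q$ the sheaf of continuous functions $h$ on open subsets of $Q$ such that $h \circ q$ is holomorphic.

\begin{defn}
A {\bf separating map} on an open subset $U$ of $Q$ is a continuous injection $j : U \to H$ whose coordinates are sections of $\Oc_Q$.
\end{defn}

Assume that $Q$ is covered by the domains of separating maps. On a connected open subset of $X_{reg} \cap q^{-1}(U)$, the rank of $j \circ q$ is the generic codimension of the fibers of $q$. So it does not depend on $j$, and it is constant because $X_{reg}$ is connected. We call it the rank of $q$.

\begin{thm}\label{global}
Assume that $Q$ is locally compact and countable at infinity, that $q(X)$ is dense in $Q$, and that $Q$ is covered by the domains $U$ of separating maps $j$ such that
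$$ \Ha^{2r-1}\big( j(U \setminus q(X)) \big) = 0, $$
where $r \geq 1$ is the rank of $q$. Then $(Q, \Oc_Q)$ is an irreducible weakly normal complex space of dimension $r$.
\end{thm}

\parag{Proof} By e) we may assume that $X$ is a connected manifold; this changes neither $q(X)$ nor $\Oc_Q$. After shrinking the sets $U$, each $j$ is a homeomorphism onto a locally compact set $A$, and theorem \ref{main} applies to $j \circ q : q^{-1}(U) \to A$.

Let $Q'$ be the closed set of points near which $(Q, \Oc_Q)$ is not a weakly normal complex space of pure dimension $r$. We claim that $j(Q' \cap U) = A'$. Near a point outside $Q'$, the map $j$ is a chart of $A$. Conversely, let $\psi : Z \to A$ be a chart, and use $j^{-1} \circ \psi$ to identify $Z$ with an open subset of $Q$. By lemma \ref{pullback} the map $q : q^{-1}(Z) \to Z$ is holomorphic, so $\Oc_Z \subset \Oc_Q$ on $Z$.

For the opposite inclusion, let $Z^* \subset Z_{reg}$ be the set where $\psi$ is an immersion. Its complement in $Z_{reg}$ is analytic and nowhere dense. Let $Z_1$ be the set of points of $Z^*$ which are images of points where $d(j \circ q)$ has rank $r$. At those points $q$ is a submersion. So $Z_1$ is open, and the local sections of $\Oc_Q$ are holomorphic on $Z_1$. The chart $\psi$ is locally bi-Lipschitz on $Z^*$ and maps $Z^* \setminus Z_1$ into the negligible set $E$ of section 2. Hence $\Ha^{2r-1}(Z_{reg} \setminus Z_1) = 0$. By d) and b), the local sections of $\Oc_Q$ are holomorphic on $Z$. This proves the claim.

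By assertion i) of theorem \ref{main}, $Q' \neq Q$. As $q(X)$ is dense, $q^{-1}(Q') \neq X$. By assertion ii), the interior of $q^{-1}(Q')$ is closed in $X$, so it is empty. Thus no component of any $q^{-1}(U)$ is mapped into $Q'$, and assertion iii) gives $Q' = \emptyset$. Finally, the dense set $q(X)$ lies in one irreducible component of $Q$, so $Q$ is irreducible. $\hfill \blacksquare$

\subsection{The direct image theorem.}

\begin{thm}\label{direct}
Let $f : X \to Y$ be a holomorphic map of complex spaces, with $X$ irreducible.
\begin{enumerate}[i)]
\item The set $f(X)$ is an analytic subset of $Y$ if and only if it is closed.
\item If $f$ has rank $r \geq 1$ and $\Ha^{2r-1}\big(\overline{f(X)} \setminus f(X)\big) = 0$, then $\overline{f(X)}$ is an irreducible analytic subset of $Y$ of dimension $r$.
\end{enumerate}
\end{thm}

Here negligible sets of $Y$ are defined by means of local embeddings in spaces $\C^m$.

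\parag{Proof} Assertion i) follows from ii), the case of a constant map being trivial. For ii), replace $X$ by its normalization and put $Q := \overline{f(X)}$. The local embeddings of $Y$ give separating maps, so theorem \ref{global} applies. The inclusion $Q \to Y$ is then holomorphic, proper and injective, and we conclude by a). $\hfill \blacksquare$

\bigskip

For example, a linear projection of an irreducible analytic subset of $\C^m$ is analytic exactly when it is closed. By Chow's theorem, a closed holomorphic image of a connected manifold in a projective space is algebraic.

\parag{Examples}
\begin{enumerate}
\item The inclusion of the unit ball in $\C^r$ shows that ``zero measure'' cannot be replaced by ``finite measure'' in ii).
\item Two irreducible components are already too many, even if they have the same rank. The union of the graph of $e^{1/z}$ and of the line $\{z = 0\}$ is closed in $\C^2$ and is not analytic. So Kuhlmann's theorem keeps its role for reducible sources.
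\item A map with closed image need not be semi-proper. Blow up the origin of $\C^2$ and remove one point from the exceptional curve. The resulting manifold maps onto $\C^2$, but no compact subset of it covers a neighbourhood of the origin.
\end{enumerate}

\subsection{Cartan's criterion.}

\begin{thm}\label{cartan}
Let $X$ be an irreducible weakly normal complex space and let $q : X \to Q$ be a continuous surjection onto a Hausdorff space. Then $(Q, \Oc_Q)$ is a complex space if and only if the two following conditions hold.
\begin{enumerate}[i)]
\item $Q$ is locally compact.
\item Each point of $Q$ has an open neighbourhood $U$ whose points are separated by $\Oc_Q(U)$.
\end{enumerate}
This complex space is then irreducible and weakly normal.
\end{thm}

\parag{Proof} The conditions are clearly necessary. Assume that they hold, and let $K \subset U$ be a compact neighbourhood of a given point. The complement of the diagonal in $K \times K$ is a continuous image of a subspace of $X \times X$, so it is a Lindel\"of space. Hence countably many functions $h_m \in \Oc_Q(U)$ separate the points of $K$. After rescaling we have $\vert h_m\vert \leq 2^{-m}$ on $K$, and $(h_m)$ is a separating map on the interior of $K$. If $q$ has rank $0$, then $Q$ is a point. Otherwise theorem \ref{global} applies, with empty exceptional sets. $\hfill \blacksquare$

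\parag{Remark} The topology of $Q$ may be any Hausdorff topology for which $q$ is continuous. When it is the quotient topology, i) forces $q$ to be semi-proper, which is the setting of [G.83]. The theorem goes further for coarser topologies, such as those induced by a Banach space or by a space of cycles.

\begin{cor}\label{banach}
Let $f$ be a holomorphic map from an irreducible weakly normal complex space $X$ to a Banach space. Then $Q := f(X)$, with the induced topology and the sheaf $\Oc_Q$, is a complex space if and only if it is locally compact.
\end{cor}

\parag{Proof} The continuous linear forms give condition ii). $\hfill \blacksquare$

\parag{Example} In infinite dimension a closed image need not be locally compact. Put $e(u) := (u^m/\sqrt{m!})_{m \geq 0} \in H$ and $f(t, u) := t\,e(u)$ for $(t, u) \in \C^2$. The vectors $e(u)/\Vert e(u)\Vert$ tend weakly to $0$ when $u \to \infty$. It follows that $f(\C^2)$ is closed, and that it is not locally compact at the origin.

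\begin{cor}\label{strata}
Let $Q$ be a locally compact Hausdorff space which is the union of countably many subsets $Q_i$, $i \geq 0$, each one being the image of an irreducible weakly normal complex space $X_i$ by a continuous injection. Assume that $Q_0$ is dense and that $\dim X_i < \dim X_0$ for $i \geq 1$. Assume also that the points of $Q$ are locally separated by continuous functions which are holomorphic on every $X_i$. Then $Q$, with the sheaf of continuous functions which are holomorphic on $X_0$, is an irreducible weakly normal complex space.
\end{cor}

\parag{Proof} Put $r := \dim X_0$; we may assume $r \geq 1$. The argument given for theorem \ref{cartan} provides separating maps $j$ which are holomorphic on every $X_i$. By $(*)$, the sets $j(U \setminus Q_0)$ are $\Ha^{2r-1}$-negligible. Apply theorem \ref{global} to $X_0 \to Q$. $\hfill \blacksquare$

\bigskip

In theorem 9.2 of [BB.66] the union of the strata of dimension at most $d$ is required to be closed for each $d$. There are also hypotheses of local connectedness and of extension of functions from the strata, and the conclusion includes normality. The corollary shows that none of these is needed to obtain a complex space.

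\section{Cycles and meromorphic quotients.}

\subsection{Universal reparametrization.}

We use the space $\mathcal{C}_n^f(M)$ of finite type $n$-cycles of a complex space $M$, and the notion of f-analytic family, as defined in [B.13] and [BM.23]. Such a family is an analytic family whose classifying map to $\mathcal{C}_n^f(M)$ is continuous. We need one fact from the appendix of [B.13]. Each cycle has an open neighbourhood $\mathcal{V}$ in $\mathcal{C}_n^f(M)$ on which finitely many scales define a continuous injection $\alpha$ into a Banach space, and $\alpha \circ \varphi$ is holomorphic for the classifying map $\varphi$ of any f-analytic family.

\begin{thm}\label{cycles}
Let $S$ be an irreducible weakly normal complex space, and let $\varphi : S \to \mathcal{C}_n^f(M)$ classify an f-analytic family. Then $Q := \varphi(S)$, with the induced topology and the sheaf $\Oc_Q$, is a complex space if and only if it is locally compact. In this case the tautological family on $Q$ is f-analytic. Any f-analytic family of cycles belonging to $Q$, parametrized by a weakly normal space $T$, is induced from it by a unique holomorphic map $T \to Q$.
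\end{thm}

\parag{Proof} The maps $\alpha$, followed by linear forms, give condition ii) of theorem \ref{cartan}. This proves the first assertion.

The tautological family is continuous for the topology of $\mathcal{C}_n^f(M)$. In a scale $(U, B, j)$ adapted to one of its cycles, it is described near this cycle by a continuous map $Q_1 \times U \to \Sym^k(B)$, with $Q_1$ open in $Q$. This map is holomorphic on $U$ for each fixed cycle. For each fixed point of $U$ it is holomorphic on $Q_1$, by the definition of $\Oc_Q$, because its pull-back to $S$ is holomorphic. By Cauchy's formula it is holomorphic on $Q_1 \times U$. So the family is f-analytic.

Finally, the classifying map $\gamma : T \to Q$ is continuous. Its graph is locally defined in $T \times Q$ by the holomorphic equation $\alpha(\gamma(t)) = \alpha(C)$. So $\gamma$ is holomorphic by b). $\hfill \blacksquare$

\parag{Remark} The image of a semi-proper map is locally compact, so this contains the direct image theorem of [B.13] for irreducible weakly normal $S$. Example 3 above, seen as a family of $0$-cycles, shows that the new hypothesis is strictly weaker. For the space $\mathcal{C}_n^{loc}(M)$ of all closed cycles, theorem \ref{cartan} shows that local separation is the only further obstruction.

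\subsection{Foliations of compact manifolds.}

In [B.13] the graph of the equivalence relation is assumed to be analytic from the start. For the leaves of a foliation, or the orbits of a group, the graph is only given as the image of a map which is not proper. Theorem \ref{direct} is suited to this situation.

Let $X$ be a compact connected complex manifold and let $\mathcal{F}$ be a singular holomorphic foliation of $X$. Let $X^0$ be a dense Zariski open set on which $\mathcal{F}$ is regular, with leaves of dimension $n$. Let $R \subset X^0 \times X^0$ be the set of pairs of points lying on the same leaf, let $\bar R$ be its closure in $X \times X$, and put $d := \dim X + n$.

\begin{defn}
A {\bf meromorphic quotient} of $\mathcal{F}$ is a meromorphic map $q$ from $X$ onto a compact complex space, holomorphic on a dense Zariski open set $X^1 \subset X^0$, such that two points of $X^1$ have the same image if and only if they lie on the same leaf.
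\end{defn}

\begin{thm}\label{foliation}
The foliation $\mathcal{F}$ has a meromorphic quotient if and only if $\Ha^{2d-1}(\bar R \setminus R) = 0$.
\end{thm}

\parag{Proof} The holonomy groupoid $G$ of $\mathcal{F}$ on $X^0$ is a connected complex manifold of dimension $d$. It is Hausdorff because the holonomy is analytic (see [W.83]). Its two projections to $X^0$ are submersions, and together they give an immersion $G \to X \times X$ with image $R$.

Assume that $\bar R \setminus R$ is negligible. By theorem \ref{direct}, $\bar R$ is an irreducible compact analytic set of dimension $d$. We apply to its first projection the geometric flattening theorem of [B.78]: the reduced generic fibers of a proper surjective map of irreducible spaces define a meromorphic map to the space of compact cycles. We get a meromorphic map $q$ from $X$ onto a compact analytic subset of $\mathcal{C}_n(X)$. On a dense Zariski open set $X^1 \subset X^0$ it is holomorphic, and $q(x)$ is the fiber $\bar R_x$, which has pure dimension $n$.

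After shrinking $X^1$, no irreducible component of $\bar R_x$ lies in $X \setminus X^0$. We may also assume that the number of these components is constant. To see this, take a resolution of $\bar R$, and restrict to the Zariski open set over which it is a submersion whose exceptional locus is nowhere dense in each fiber.

The set $\bar R \cap (X^0 \times X^0)$ is a union of products of two leaves, because $R$ is. So $\bar R_x \cap X^0$ is a union of leaves which depends only on the leaf of $x$. For $x \in X^1$ it is analytic of dimension $n$, hence it is locally a finite union of plaques, and its irreducible components are leaves. For almost every $x$ the fiber of $\bar R \setminus R$ over $x$ is $\Ha^{2n}$-negligible, by Eilenberg's inequality, and then $\bar R_x \cap X^0$ is the leaf of $x$ alone. As the number of components is constant, this holds for every $x \in X^1$. So $q$ is a meromorphic quotient.

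Conversely, let $q : X \dashrightarrow Q$ be a meromorphic quotient, with graph $\tilde X$. The image $\tilde R$ of $\tilde X \times_Q \tilde X$ in $X \times X$ is analytic. Its trace on $X^1 \times X^1$ is $R^1 := R \cap (X^1 \times X^1)$. The set $R^1$ is the image of a dense open subset of $G$, so it has pure dimension $d$ and is dense in $R$. Hence $\bar R$ is the union of the irreducible components of $\tilde R$ which meet $X^1 \times X^1$. Then $\bar R \setminus R$ is contained in the analytic set $\bar R \setminus R^1$, which has dimension less than $d$. $\hfill \blacksquare$

\parag{Remark} The theorem applies to any holomorphic action of a connected complex Lie group on $X$, with $X^0$ the union of the orbits of maximal dimension. No compactification of the group and no K\"ahler assumption is needed.

\section{Appendix.}

We prove here the two lemmas on charts used above. Recall that the common zero set of any family of holomorphic functions is analytic, and that a decreasing sequence of analytic sets is stationary on each compact set.

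\begin{lemma}\label{finite}
Let $T$ be a complex space of pure dimension $r$ and let $\psi : T \to H$ be holomorphic. Assume that $U := \psi(T)$ is locally compact and that $\psi : T \to U$ is proper with finite fibers. Then $U$ is analytic at each of its points.
\end{lemma}

\parag{Proof} Let $K$ be a compact neighbourhood of a point of $U$, with interior $U_1$. Let $\pi_m : H \to \C^m$ be the projection on the first $m$ coordinates. The analytic sets $\{(y, y') \in T \times T \ / \ \pi_m\psi(y) = \pi_m\psi(y')\}$ decrease, so they are stationary on $\psi^{-1}(K) \times \psi^{-1}(K)$. Hence $\pi_m$ is injective on $K$ for some $m$. It maps $U_1$ homeomorphically onto a set $Z$ which is closed in an open subset $\Omega$ of $\C^m$.

The map $\pi_m\psi : \psi^{-1}(U_1) \to \Omega$ is proper with finite fibers. By a), $Z$ is analytic of pure dimension $r$. For the same reason, each coordinate of the continuous inverse $Z \to U_1$ has an analytic graph. By b), this inverse is holomorphic on the weak normalization of $Z$, which is homeomorphic to $Z$. $\hfill \blacksquare$

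\begin{lemma}\label{pullback}
Let $\psi : Z \to C$ be a chart and let $h : Y \to H$ be a holomorphic map on a complex space. Assume that $h^{-1}(C)$ is closed and that $h(Y) \cap C \subset \psi(Z)$. Then $h^{-1}(C)$ is an analytic subset of $Y$. If moreover $Y$ is weakly normal and $h(Y) \subset C$, then $\psi^{-1} \circ h$ is holomorphic.
\end{lemma}

\parag{Proof} The set $\{(y, x) \in Y \times Z \ / \ h(y) = \psi(x)\}$ is analytic. It is the graph of the continuous map $\psi^{-1} \circ h$, defined on the closed set $h^{-1}(C)$. So its projection to $Y$ is proper and injective. Apply a) for the first assertion and b) for the second. $\hfill \blacksquare$

\parag{References}
\begin{enumerate}

\item{[A.91]} Aupetit, B. \textit{A primer on spectral theory}, Springer (1991).

\item{[AW.98]} Alexander, H. and Wermer, J. \textit{Several complex variables and Banach algebras}, third edition, Springer (1998).

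\item{[B.78]} Barlet, D. \textit{Majoration du volume des fibres g\'en\'eriques et forme g\'eom\'etrique du th\'eor\`eme d'aplatissement}, S\'eminaire Lelong-Skoda 1978-1979, L.N. 822 (1980), p. 1-17.

\item{[B.13]} Barlet, D. \textit{Quasi-proper meromorphic equivalence relations}, Math. Z. 273 (2013), p. 461-484; arXiv:1006.0309.

\item{[Ba.72]} Basener, R. \textit{A condition for analytic structure}, Proc. Amer. Math. Soc. 36 (1972), p. 156-160.

\item{[BB.66]} Baily, W. and Borel, A. \textit{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966), p. 442-528.

\item{[Bi.63]} Bishop, E. \textit{Holomorphic completions, analytic continuation, and the interpolation of semi-norms}, Ann. of Math. 78 (1963), p. 468-500.

\item{[BM.23]} Barlet, D. and Magn\'usson, J. \textit{Cycles of finite type}, arXiv:2305.13005.

\item{[BMi.97]} Bierstone, E. and Milman, P. \textit{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. 128 (1997), p. 207-302.

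\item{[C.58]} Cartan, H. \textit{Prolongement des espaces analytiques normaux}, Math. Ann. 136 (1958), p. 97-110.

\item{[C.60]} Cartan, H. \textit{Quotients of complex analytic spaces}, Contributions to function theory, Tata Institute (1960), p. 1-15.

\item{[Ch.89]} Chirka, E. \textit{Complex analytic sets}, Kluwer (1989).

\item{[Ch.17]} Chirka, E. \textit{On the removable singularities of complex analytic sets}, arXiv:1701.02170.

\item{[G.83]} Grauert, H. \textit{Set theoretic complex equivalence relations}, Math. Ann. 265 (1983), p. 137-148.

\item{[GR.84]} Grauert, H. and Remmert, R. \textit{Coherent analytic sheaves}, Springer (1984).

\item{[K.64]} Kuhlmann, N. \textit{\"Uber holomorphe Abbildungen komplexer R\"aume}, Arch. Math. 15 (1964), p. 81-90.

\item{[M.00]} Mathieu, D. \textit{Universal reparametrization of a family of cycles: a new approach to meromorphic equivalence relations}, Ann. Inst. Fourier 50 (2000), p. 1155-1189.

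\item{[N.62]} Nishino, T. \textit{Sur les ensembles pseudoconcaves}, J. Math. Kyoto Univ. 1 (1962), p. 225-245.

\item{[PS.04]} Peterzil, Y. and Starchenko, S. \textit{Subanalytic sets and complex analytic geometry}, arXiv:math/0410274.

\item{[R.57]} Remmert, R. \textit{Holomorphe und meromorphe Abbildungen komplexer R\"aume}, Math. Ann. 133 (1957), p. 328-370.

\item{[RS.53]} Remmert, R. and Stein, K. \textit{\"Uber die wesentlichen Singularit\"aten analytischer Mengen}, Math. Ann. 126 (1953), p. 263-306.

\item{[Sh.68]} Shiffman, B. \textit{On the removal of singularities of analytic sets}, Michigan Math. J. 15 (1968), p. 111-120.

\item{[Sl.86]} S\l odkowski, Z. \textit{Local maximum property and $q$-plurisubharmonic functions in uniform algebras}, J. Math. Anal. Appl. 115 (1986), p. 105-130.

\item{[W.83]} Winkelnkemper, H. E. \textit{The graph of a foliation}, Ann. Global Anal. Geom. 1 (1983), p. 51-75.

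\end{enumerate}

\end{document}
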